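\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,mathrsfs}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}{Remark}[section]

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\KK}{\mathcal{K}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\BB}{\mathcal{B}}
\newcommand{\Sp}{\mathscr{S}}
\newcommand{\pp}{\mathfrak{p}}
\newcommand{\pv}{\mathrm{p.v.}}
\renewcommand{\Re}{\operatorname{Re}}

\begin{document}
\title[Strichartz estimates on singular cones]{Global-in-time Strichartz estimates on cones with singular cross sections and critical potentials}
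\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove global-in-time Strichartz estimates without loss for the Schr\"odinger equation on a metric cone of dimension $n\geq3$ whose cross section $Y$ may have faces, edges and corners, with a potential $V_0(y)r^{-2}$ that may be singular along them. The only spectral assumption is that the operator is nonnegative. The endpoint estimates hold if and only if its angular part is strictly positive. The result covers all polyhedral cones with Dirichlet or Neumann conditions and all nonnegative many-body Hamiltonians with inverse-square interactions. When $Y$ is smooth and $n\geq4$ we allow $V_0\in L^{(n-1)/2}(Y)$, and this exponent is optimal. This extends a theorem of Zhang and Zheng, and gives the double endpoint estimate for critical magnetic potentials left open by Jia and Zhang.
\end{abstract}

\maketitle
\tableofcontents

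\section{Introduction and statement of the main results}

This paper has two aims. The first is to extend the Strichartz estimates of Zhang and Zheng \cite{ZZ} from cones over smooth closed manifolds to cones with non-isolated singularities. The second is to find out how negative and how rough the scaling-critical potential may be.

\subsection{The setting}
Put $d=n-1$. Let $Y$ be a compact metric space with an open dense subset which is a smooth $d$-manifold with Riemannian metric $h$. We equip $Y$ with the volume measure of $h$. Let $V_0$ be a real function on $Y$, and let $\Gamma\subset Y$ be a closed set, on which the Dirichlet condition is imposed. On Lipschitz functions vanishing near $\Gamma$ consider the form
\[
\pp_0(f)=\int_Y|\nabla_hf|^2+\Big(V_0+\frac{(d-1)^2}{4}\Big)|f|^2 .
\]
Given such data $(Y',h',V',\Gamma')$ in dimension $d-1$, the spherical suspension $\Sigma Y'$ is $[0,\pi]_\rho\times Y'$ with each end collapsed to a pole. Its distance is given by
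$\cos\mathrm{dist}=\cos\rho_1\cos\rho_2+\sin\rho_1\sin\rho_2\cos\min(\pi,\mathrm{dist}(y_1',y_2'))$, and its data are
\[
h=d\rho^2+\sin^2\!\rho\;h',\qquad V_0=V'/\sin^2\rho,\qquad \Gamma=\{\text{poles}\}\cup\big((0,\pi)\times\Gamma'\big).
\]
If $Y'$ is connected, $V'=0$ and $\Gamma'=\emptyset$, we also allow the choice $\Gamma=\emptyset$.

\begin{definition}
A \emph{section} of dimension $0$ is a finite set with counting measure, $\Gamma=\emptyset$ and any $V_0$. For $d\geq1$, we call $(Y,h,V_0,\Gamma)$ a \emph{section} if near each of its points it is modelled on either
\begin{enumerate}
\item[(i)] a smooth closed Riemannian manifold, with $V_0=0$ and $\Gamma=\emptyset$, near one of its points; or
\item[(ii)] the suspension $\Sigma Y'$ of a section of dimension $d-1$, near a pole.
\end{enumerate}
Here ``modelled on'' means that there is a bi-Lipschitz chart which preserves the base point, $h$ and $\Gamma$, and changes $V_0$ by a bounded function.
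\end{definition}

Smooth closed manifolds and spherical polyhedra with bounded $V_0$ are sections. So are spheres with inverse-square singularities along an arrangement of great subspheres.

Suppose that $\pp_0$ is bounded below. Let $P_0$ be the operator of its closure, and $H^s(Y)$, $|s|\leq1$, the Sobolev scale of $P_0$. We allow a further perturbation of first order,
\begin{equation}\label{B}
P=P_0+B,\qquad B:H^{1/2}(Y)\to H^{-1/2}(Y)\ \text{ bounded and symmetric}.
\end{equation}
On the cone $X=C(Y)=(0,\infty)_r\times Y$, with measure $r^{n-1}dr\,dy$, we study
\begin{equation}\label{L}
\LL=-\partial_r^2-\frac{n-1}r\partial_r+\frac{P-(n-2)^2/4}{r^2}.
\end{equation}
For $B=0$ this is $\Delta_g+V_0r^{-2}$, where $\Delta_g$ is the positive Laplacian of $g=dr^2+r^2h$. By the sharp Hardy inequality, $\LL$ is nonnegative on $C_c^\infty(0,\infty)\otimes H^1(Y)$ if $P\geq0$, and is unbounded below otherwise. We assume $P\geq0$ and take the Friedrichs extension.

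\subsection{The Strichartz estimates}
A pair $(q,p)$ is \emph{admissible} if $2\leq q\leq\infty$ and $2/q+n/p=n/2$. For admissible $(q,p)$ and $(\tilde q,\tilde p)$ we ask whether
\begin{gather}
\|e^{it\LL}u_0\|_{L^q(\R;L^p(X))}\leq C\|u_0\|_{L^2(X)},\label{hom}\\
\Big\|\int_0^te^{i(t-t')\LL}F(t')\,dt'\Big\|_{L^q(\R;L^p(X))}\leq C\|F\|_{L^{\tilde q'}(\R;L^{\tilde p'}(X))}.\label{inhom}
\end{gather}
Zhang and Zheng \cite[Theorem 1.1]{ZZ} obtained all these estimates when $Y$ is a smooth closed manifold, $V_0\in C^\infty(Y)$, $B=0$ and $P>0$. Later work on smooth cross sections \cite{JZ1,JZ3,Ta} concerns the $L^1\to L^\infty$ dispersive estimate, which can fail because of conjugate points. For the round sphere and smooth electromagnetic potentials with $P>0$, Jia and Zhang \cite{JZ2} proved \eqref{hom} and \eqref{inhom} except for $q=\tilde q=2$.

In dimension two, Ford \cite{Fo} treated flat cones, which led to estimates on polygonal domains \cite{BFHM,BMW}. We know of no corresponding result for general polyhedral cones in higher dimensions.

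On $\R^n$, potentials with one inverse-square singularity were treated by Burq, Planchon, Stalker and Tahvildar-Zadeh \cite{BPST1,BPST2}. Bouclet and Mizutani \cite{BM} obtained the double endpoint for a class of potentials in $L^{n/2,\infty}(\R^n)$; for $V_0r^{-2}$, membership of this space means $V_0\in L^{n/2}(\mathbb S^{n-1})$. The radial potential with the critical Hardy constant was studied by Suzuki \cite{Suz} and Mizutani \cite{Mi}. For a potential singular along a single subspace see \cite{FZ}, and for small many-body interactions see \cite{Hong}.

\subsection{The main results}

\begin{theorem}[Singular cross sections]\label{thm1}
Let $n\geq3$, let $Y$ be a section of dimension $n-1$, and let $P\geq0$ be as in \eqref{B}.
\begin{enumerate}
\item[(a)] The estimates \eqref{hom} and \eqref{inhom} hold for all admissible pairs with $q,\tilde q>2$.
\item[(b)] If $\ker P=0$, they hold for all admissible pairs, including $q=\tilde q=2$.
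\item[(c)] If $\ker P\neq0$, then \eqref{hom} fails for $q=2$, and \eqref{inhom} fails whenever $q=2$ or $\tilde q=2$.
\end{enumerate}
\end{theorem}

\begin{theorem}[Rough potentials]\label{thm2}
Let $(Y,h)$ be a smooth closed manifold of dimension $n-1\geq2$. Let $V_0\in L^\alpha(Y)$ be real, where $\alpha\geq(n-1)/2$ and $\alpha>1$, and let $B$ be as in \eqref{B} for the usual Sobolev spaces. If
\[
P=\Delta_h+V_0+(n-2)^2/4+B\geq0,
\]
then {\rm(a)}, {\rm(b)} and {\rm(c)} hold.

If $n\geq4$, the exponent is optimal. On every such $Y$ there is $V_0\geq0$, lying in $L^\alpha(Y)$ for all $\alpha<(n-1)/2$, such that \eqref{hom} with $B=0$ fails for every admissible pair other than $(\infty,2)$.
\end{theorem}

\begin{remark}
Each theorem contains \cite[Theorem 1.1]{ZZ}, which is not used in the proofs. If $a$ is a real Lipschitz one-form on a smooth $Y$, then $B=(i\nabla_h+a)^2-\Delta_h$ maps $H^1\to L^2$ and $L^2\to H^{-1}$, so it satisfies \eqref{B}. This gives the double endpoint estimate left open in \cite[Remark 1.1]{JZ2}.
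\end{remark}

\begin{remark}
We do not treat cross sections with a general curved boundary, or general $L^{(n-1)/2}$ potentials on singular sections. The case $n=3$, $\alpha=1$ of Theorem \ref{thm2} is also left undecided.
\end{remark}

We outline the argument. The operator $r^{-1}P^{1/4}$ satisfies an exact local smoothing identity. On $\R^n$ this gain of half an angular derivative is due to Hoshiro \cite{Hos} and Sugimoto \cite{Sug}, and the computation by Hankel transform is as in \cite{BPST1}. Consequently every first-order operator on $Y$, of any size, is a harmless perturbation. Commutators with cutoffs are such operators, so the problem is local on $Y$. Near a singular ray the cone looks like $\R\times C(Y')$, and we can use induction on the dimension of the section. The use of local smoothing to absorb potentials and commutators follows \cite{RS,ST}, and the iteration of Duhamel's formula at the endpoint follows \cite{BM,ZZ}.

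Two further ingredients are needed. To reach the endpoint, we compute the Morawetz multiplier behind the smoothing identity and prove that it is bounded on $L^p$. For smooth $Y$, we compare $\sqrt P$ with an operator with integer spectrum by means of smoothed spectral projectors, as in \cite{So}. This removes the diffracted wave and all conjugate points. What remains is estimated by the Hadamard parametrix on $Y$, which was used for Schr\"odinger kernels on cones in \cite{JZ1,JZ2}.

\subsection{Applications}
By a \emph{polyhedral cone} we mean the interior of a finite union of closed convex polyhedral cones with vertex $0$. It need not be convex.

\begin{corollary}\label{cor1}
Let $n\geq3$. The Dirichlet and Neumann Laplacians of any polyhedral cone in $\R^n$ satisfy \eqref{hom} and \eqref{inhom} for all admissible pairs. On a bounded Lipschitz polyhedron $\Omega\subset\R^n$, with either boundary condition and $(q,p)$ admissible,
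\[
\|e^{it\Delta}u_0\|_{L^q([0,1];L^p(\Omega))}\leq C\|(1-\Delta)^{1/(2q)}u_0\|_{L^2(\Omega)}.
\]
\end{corollary}

The last estimate extends the theorem of \cite{BFHM} to all dimensions.

\begin{corollary}\label{cor2}
Let $E_1,\dots,E_M$ be proper linear subspaces of $\R^n$, $n\geq3$, and let $a_j\in\R$. Suppose that
\[
H=-\Delta+\sum_ja_j\,\mathrm{dist}(x,E_j)^{-2}
\]
is nonnegative on $C_c^\infty(\R^n\setminus\bigcup E_j)$. Then its Friedrichs extension satisfies \eqref{hom} and \eqref{inhom} for $q,\tilde q>2$. The endpoint estimates hold if and only if $H\geq c|x|^{-2}$ for some $c>0$.
\end{corollary}

This includes $-\Delta+\sum_{i<j}a_{ij}|x_i-x_j|^{-2}$ in the whole range of couplings for which it is bounded below.

We write $a\lesssim b$ for $a\leq Cb$, and $\langle a\rangle=(1+|a|^2)^{1/2}$. A norm without subscript is the $L^2$ norm in all variables present. Section 2 collects facts on radial operators and on sections. Section 3 proves the smoothing identity and a transference principle. Section 4 treats smooth cross sections. Theorem \ref{thm1} and its corollaries are proved in Section 5, and Theorem \ref{thm2} in Section 6.

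\section{Preliminaries: analysis of the radial and angular operators}

\subsection{The radial operators}
For the induction we add $k\geq0$ Euclidean variables and work on $\R^k_x\times X$. Any $n\geq1$ is now allowed, provided $N=n+k\geq3$. Put
\[
p_*=\frac{2N}{N-2},\qquad S=L^2_tL^{p_*}(\R^k\times X),\qquad S^*=L^2_tL^{p_*'}(\R^k\times X).
\]
For $\nu\geq0$ let $L_\nu$ be the operator \eqref{L} on $L^2(r^{n-1}dr)$ with $P$ replaced by $\nu^2$. Its form domain is the same for all $\nu>0$. It is diagonalized by the unitary Hankel transform, whose kernel is $(r\lambda)^{-(n-2)/2}J_\nu(r\lambda)$; see \cite{CT}. Weber's integral \cite[\S13.31]{Wa} gives
\begin{equation}\label{weber}
e^{itL_\nu}(r,r')=\frac{i}{2t}(rr')^{-\frac{n-2}2}e^{-i\frac{r^2+r'^2}{4t}}\,i^\nu J_\nu(z),\qquad z=\frac{rr'}{2t},\quad t>0.
\end{equation}
The kernel at time $-t$ is the complex conjugate, so we only estimate kernels for $t>0$.

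Let $A\geq0$ be a self-adjoint operator on a Hilbert space $\HH$ with an orthonormal basis of eigenvectors. On $L^2(dx\,r^{n-1}dr;\HH)$ let $\LL_A$ act as $-\Delta_x+L_\nu$ on the eigenspace $A=\nu$. For $k=0$ and $A=\sqrt P$ this is \eqref{L}. Forcing terms are always taken in $L^1_tL^2$, and we set
\[
\NN_AF(t)=\int_{-\infty}^te^{i(t-t')\LL_A}F(t')\,dt',\qquad \NN_A^*F(t)=\int_t^{\infty}e^{i(t-t')\LL_A}F(t')\,dt'.
\]
When $\HH=L^2(Y)$, we say that $A$ has property $(E_k)$ if $\|\NN_AF\|_S\lesssim\|F\|_{S^*}$.

Property $(E_0)$ implies \eqref{hom} and \eqref{inhom} for all admissible pairs. Indeed, $TT^*$ applied to $\NN_A+\NN_A^*$ gives \eqref{hom} for $q=2$. Minkowski's inequality and duality give \eqref{inhom} for the remaining $q,\tilde q\in\{2,\infty\}$, and one interpolates.

We use the theorem of Keel and Tao \cite[Theorem 10.1]{KT} in the following form. Let $U(t)$ be uniformly bounded operators from a Hilbert space to $L^2$, with $\|U(t)U(t')^*\|_{\BB\to\BB^*}\lesssim|t-t'|^{-\varsigma}$ for a Banach space $\BB$. Put $\BB_\vartheta=(L^2,\BB)_{\vartheta,2}$. If $0\leq\vartheta<1$ and $2/q=\varsigma\vartheta\leq1$, then $U$ is bounded into $L^q_t\BB_\vartheta^*$. For two such pairs, $F\mapsto\int_{t'<t}U(t)U(t')^*F(t')dt'$ maps $L^{\tilde q'}_t\BB_{\tilde\vartheta}$ to $L^q_t\BB_\vartheta^*$.

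\begin{lemma}\label{lem:mode}
Let $\Pi$ be the orthogonal projection onto the span of finitely many eigenfunctions of $A$. Suppose they lie in $L^p(Y)$ whenever $2\leq p<\infty$ and $n(\frac12-\frac1p)<1$. If $k\geq1$, then $\NN_A\Pi:S^*\to S$. If $k=0$, then $e^{it\LL_A}\Pi$ satisfies \eqref{hom} and \eqref{inhom} for $q,\tilde q>2$.
\end{lemma}

\begin{proof}
For such $p$ the Hankel transform maps $L^{p'}(r^{n-1}dr)$ to $L^p(r^{n-1}dr)$. To see this, split its kernel at $r\lambda=1$. Since $\frac np>\frac{n-2}2$, the function $z^{n/p-(n-2)/2}J_\nu(z)1_{z<1}$ lies in $L^{p/2}(dz/z)$. So the part $r\lambda<1$ is bounded by Young's inequality on the multiplicative group. This includes $p=2$, hence the part $r\lambda\geq1$ is bounded on $L^2$. That part also has a bounded kernel, and we interpolate.

By \eqref{weber} and the Euclidean dispersive estimate in $x$, it follows that $\|e^{it\LL_A}\Pi\|_{p'\to p}\lesssim|t|^{-N(1/2-1/p)}$. We may take $p>p_*$ if $k\geq1$, and any $p<p_*$ if $k=0$. The Keel--Tao theorem finishes the proof.
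\end{proof}

\subsection{Suspensions}
Let $\pp'$ and $\pp_\Sigma$ be the forms of $Y'$ and $\Sigma Y'$. If $f$ vanishes near the poles and $g=(\sin\rho)^{(d-2)/2}f$, an integration by parts gives
\begin{equation}\label{leg}
\begin{split}
\|f\|^2&=\int_0^\pi\|g\|_{L^2(Y')}^2\sin\rho\,d\rho,\\
\pp_\Sigma(f)&=\int_0^\pi\Big(\|\partial_\rho g\|_{L^2(Y')}^2+\tfrac14\|g\|_{L^2(Y')}^2+\frac{\pp'(g)}{\sin^2\rho}\Big)\sin\rho\,d\rho .
\end{split}
\end{equation}
Omitting the poles from $\Gamma$ changes nothing if $d\geq2$, since they have zero capacity. If $d=1$ it gives the Neumann Laplacian on $[0,\pi]$. We identify this with the Laplacian on even functions on the circle, and from now on count it among the smooth models.

If $\pp'(g_0)<0$ for some $g_0$, then $\pp_\Sigma$ is unbounded below near the pole. Indeed, take $g=w(\rho/\epsilon)g_0$, where $w\in C_c^\infty(0,\infty)$ and $\int|w'|^2\rho\,d\rho\ll\int|w|^2d\rho/\rho$, and let $\epsilon\to0$. Hence, \emph{if $\pp_0$ is bounded below, then $\pp'\geq0$ in every chart of type} (ii). The corresponding operators satisfy $P'\geq0$ and $P_\Sigma\geq\frac14$.

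The coordinates $(x,r')=(r\cos\rho,r\sin\rho)$ identify $C(\Sigma Y')$ with $\R\times C(Y')$ up to a null set, and for $k=0$
\begin{equation}\label{prod}
\LL_{\sqrt{P_\Sigma}}=-\partial_x^2+\LL_{\sqrt{P'}} .
\end{equation}
Indeed, $P'$ has discrete spectrum by Lemma \ref{lem:GN} below. On each of its eigenspaces, both sides are the Friedrichs extension of the same differential operator from $C_c^\infty$ of the open half-plane.

For real Lipschitz $\chi$ we have $\pp_0(\chi f)=\Re\pp_0(f,\chi^2f)+\||\nabla\chi|f\|^2$. Adding this identity for $\chi$ and $\sqrt{1-\chi^2}$, where $|\chi|\leq\frac12$, shows that Lipschitz functions multiply $H^1(Y)$.

\begin{lemma}\label{lem:GN}
Let $Y$ be a section with $\pp_0$ bounded below, or the suspension of a section with $\pp'\geq0$. Then $P_0$ has compact resolvent. If $2<p<\infty$ and $\gamma=d(\frac12-\frac1p)<1$, then
\begin{equation}\label{GN}
\|f\|_{L^p(Y)}\lesssim\|f\|_{H^1(Y)}^\gamma\|f\|^{1-\gamma}.
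\end{equation}
\end{lemma}

\begin{proof}
We use induction on $d$. The cases $d=0$ and $Y$ smooth are classical. By a Lipschitz partition of unity it suffices to treat $\Sigma Y'$. On the eigenspace $P'=\nu^2$, \eqref{leg} is the form of an associated Legendre operator, with eigenvalues $(\nu+\frac12+j)^2$, $j\geq0$. So the resolvent is compact. In \eqref{GN} we may treat separately the components of $f$ in $\ker P'$ and in its complement, and by symmetry we only estimate $f$ on $\rho\leq\pi/2$.

Suppose first that $f(\rho,\cdot)\perp\ker P'$. By Bernstein's inequality on $\R$ and induction, the spectral projector of $-\partial_\sigma^2+P'$ onto $[0,M^2]$ maps $L^2(\R\times Y')$ to $L^p$ with norm $O(M^\gamma)$ for $M\geq1$. Summing over dyadic $M$ gives \eqref{GN} on $\R\times Y'$. Cut $f$ and $g$ smoothly into pieces $f_j,g_j$ supported where $\rho\sim2^{-j}$, and regard $g_j$ as a function on $\R\times Y'$ through $\sigma=\log\rho$. By \eqref{leg} and the spectral gap of $P'$,
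\[
\sum_j\|g_j\|_{H^1}^2\lesssim\pp_\Sigma(f),\qquad\sum_j2^{-2j}\|g_j\|^2\lesssim\|f\|^2 .
\]
Also $\|f_j\|_p\sim2^{j(\gamma-1)}\|g_j\|_p\lesssim\|g_j\|_{H^1}^\gamma(2^{-j}\|g_j\|)^{1-\gamma}$. Square and sum, using H\"older's inequality and $p\geq2$.

Since $\ker P'$ is a finite-dimensional subspace of $L^p(Y')$, it remains to treat $g=w(\rho)\varphi(y')$ with $P'\varphi=0$. Normalize $\|f\|=\|\varphi\|=1$ and put $M^2=1+\pp_\Sigma(f)$. By \eqref{leg} and Cauchy--Schwarz, $|w|^2\lesssim M/\rho$ for $\rho\geq1/M$, and $|w|^2\lesssim M^2\log(e/M\rho)$ for $\rho\leq1/M$. As $\gamma<1$ means $(d-2)(\frac p2-1)<2$, we obtain
\[
\int_0^{\pi/2}\big(\rho^{2-d}|w|^2\big)^{\frac p2-1}|w|^2\rho\,d\rho\lesssim M^{d(\frac p2-1)}=M^{p\gamma}.\qedhere
\]
\end{proof}

By a \emph{model operator} we mean $A=(\Delta_h+n^2)^{1/2}$ on a smooth model, or $A=\sqrt{P_\Sigma}$ on a suspension with $P'\geq0$.

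\begin{lemma}\label{lem:BIP}
Let $A$ be a model operator and $2<p<\infty$. For a suspension assume $d(\frac12-\frac1p)<1$. Then, for some $c,C>0$ and all $\eta\in\R$, $\tau>0$,
\[
\|A^{i\eta}\|_{p\to p}\lesssim\langle\eta\rangle^C,\qquad\|e^{-\tau A}\|_{p\to p}\lesssim e^{-c\tau}.
\]
\end{lemma}

\begin{proof}
By induction on $d$, balls of radius $\epsilon\leq1$ have measure comparable to $\epsilon^d$. For $t\leq1$ and some $p_2>p$ we have $\|e^{-tA^2}\|_{p_2'\to p_2}\lesssim t^{-d(1/2-1/p_2)}$, by \eqref{GN} or by the heat kernel bound on a smooth manifold. The identity $\Re\pp_0(e^\phi f,e^{-\phi}f)=\pp_0(f)-\||\nabla\phi|f\|^2$ for Lipschitz $\phi$ gives the $L^2$ Davies--Gaffney estimate. By interpolation, for $p<p_1<p_2$ and balls $O,O'$ of radius $\sqrt t$ centred at $y,y'$,
\[
\|1_Oe^{-tA^2}1_{O'}\|_{p_1'\to p_1}\lesssim|O|^{\frac2{p_1}-1}e^{-c\,\mathrm{dist}(y,y')^2/t}.
\]
For $t\geq1$ this follows from the case $t=1$. Blunck's theorem \cite[Theorem 1.1]{Bl} says that, on a doubling space, this estimate implies
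\[
\|m(A^2)\|_{p\to p}\lesssim\max_{j\leq C}\sup_\lambda|\lambda^jm^{(j)}(\lambda)|,\qquad p_1'<p<p_1.
\]
Both bounds follow, since $A\geq\frac12$.
\end{proof}

\begin{lemma}\label{lem:cut}
Let $Y$ be a section with $d\geq1$ and $\pp_0$ bounded below. There are finitely many models $(Y_j,A_j)$ and real Lipschitz functions $\chi_j$, supported in the corresponding charts, such that $\sum\chi_j^2=1$ and the operators
\[
\chi_j:H^{1/2}(Y_j)\to H^{1/2}(Y),\qquad P_0\chi_j-\chi_jA_j^2:H^{1/2}(Y_j)\to H^{-1/2}(Y)
\]
are bounded.
\end{lemma}

\begin{proof}
Call a real Lipschitz function $\chi$ tame if $c_\chi(f,g)=\pp_0(\chi f,g)-\pp_0(f,\chi g)$ is $O(\|f\|_{H^1}\|g\|)$. Products of tame functions are tame, because $c_{\chi\tilde\chi}(f,g)=c_\chi(\tilde\chi f,g)+c_{\tilde\chi}(f,\chi g)$.

In a chart let $\rho$ be the model distance to the base point. Let $\chi(\rho)$ be smooth, constant near $\rho=0$ and constant outside a small ball. Integration by parts in $\rho$ gives $c_\chi(f,g)=-\langle2\chi'\partial_\rho f+(\operatorname{div}\nabla\chi)f,g\rangle$. So $\chi$ is tame; in a suspension we use \eqref{leg} to bound $\chi'\partial_\rho f$.

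Choose finitely many such functions $0\leq\phi_j\leq1$, supported in charts, such that the sets $\{\phi_j=1\}$ cover $Y$. The functions $\chi_j=\sin(\frac\pi2\phi_j)\prod_{i<j}\cos(\frac\pi2\phi_i)$ are tame, and $\sum\chi_j^2=1$. In the chart, $P_0\chi_j-\chi_jA_j^2$ is the skew-Hermitian form $c_{\chi_j}$ plus a bounded potential. Hence it maps $H^1\to L^2$ and $L^2\to H^{-1}$. Both claims follow by interpolation.
\end{proof}

\section{Local smoothing and a transference principle}

In this section $A\geq c>0$, and we drop the subscript $A$ from $\LL_A$ and $\NN_A$.

\subsection{The local smoothing identity}
Let $\delta_\tau f(r)=e^{n\tau/2}f(e^\tau r)$, and define
\begin{equation}\label{G}
Z=r^{-1}A^{1/2},\qquad G=\frac\pi4-\frac i4\,\pv\!\int_\R\frac{e^{-|\tau|A}}{\sinh\tau}\,\delta_\tau\,d\tau .
\end{equation}
Let $0\leq\gamma\leq1$ and $\sigma=\log r$. Acting on $r^{n/2-\gamma}f$, the operator $G$ becomes the Fourier multiplier $\mathsf g_\gamma(D_\sigma,A)$, where
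\begin{equation}\label{g}
\begin{split}
\mathsf g_\gamma(\xi,\nu)&=\frac\pi4-\frac i4\,\pv\!\int\frac{e^{\gamma\tau-\nu|\tau|+i\tau\xi}}{\sinh\tau}\,d\tau\\
&=\frac\pi4+\frac12\arctan\frac\xi\nu-\frac i4\int e^{-\nu|\tau|+i\tau\xi}\Big(\frac{e^{\gamma\tau}}{\sinh\tau}-\frac1\tau\Big)d\tau .
\end{split}
\end{equation}
The last bracket is bounded. Taking $\gamma=0$ and $\gamma=1$, we see that $G$ and $r^{-1}Gr$ are bounded on $L^2$.

\begin{proposition}\label{prop:smooth}
We have $\int_\R\|Ze^{it\LL}f\|^2dt=\frac\pi2\|f\|^2$ and
\begin{equation}\label{mor}
\|Z\NN F\|^2=2\Re\langle G\NN F,F\rangle,\qquad\|Z\NN^*F\|^2=2\Re\langle(\tfrac\pi2-G)\NN^*F,F\rangle .
\end{equation}
In particular, if $Z\Phi\in L^1_tL^2$, then
\begin{equation}\label{super}
\|Z\NN Z\Phi\|+\|Z\NN^*Z\Phi\|\lesssim\|\Phi\|.
\end{equation}
\end{proposition}

\begin{proof}
We first show that $\int_0^\infty\|Ze^{it\LL}f\|^2dt=\langle Gf,f\rangle$. We may assume that $k=0$, that $A=\nu$ is a scalar, and that the Hankel transform of $f$ is $\lambda^{-(n-1)/2}g(\lambda)$ with $g\in C_c^\infty(0,\infty)$. The Weber--Schafheitlin integral \cite[\S13.42]{Wa},
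\[
\int_0^\infty J_\nu(r\lambda)J_\nu(r\lambda')\frac{dr}r=\frac1{2\nu}e^{-\nu|\log(\lambda'/\lambda)|},
\]
gives
\[
\|Ze^{it\LL}f\|^2=\frac12\iint\sqrt{\lambda\lambda'}\,e^{-\nu|\log(\lambda'/\lambda)|}e^{it(\lambda'^2-\lambda^2)}g(\lambda')\overline{g(\lambda)}\,d\lambda'd\lambda .
\]
Integrate against $e^{-\epsilon t}$ over $t>0$ and let $\epsilon\to0$. The oscillating factor becomes $\pi\delta(\lambda'^2-\lambda^2)+i\,\pv(\lambda'^2-\lambda^2)^{-1}$. With $\lambda'=e^\tau\lambda$ the result is
\[
\frac\pi4\|g\|^2+\frac i4\,\pv\!\int\frac{e^{-\nu|\tau|}}{\sinh\tau}\,\big\langle e^{\tau/2}g(e^\tau\cdot),g\big\rangle_{L^2(d\lambda)}\,d\tau .
\]
This equals $\langle Gf,f\rangle$, because the Hankel transform exchanges $\delta_\tau$ and $\delta_{-\tau}$. For $t<0$ the second term changes sign, and we get $\frac\pi2-G$.

Now expand $\|Z\NN F\|^2$ as an integral over $t',t''<t$. By polarization, the region $t'<t''$ contributes $\iint_{t'<t''}\langle Ge^{i(t''-t')\LL}F(t'),F(t'')\rangle=\langle G\NN F,F\rangle$. The other region contributes the complex conjugate. The case of $\NN^*$ is the same. Finally, $ZG=(r^{-1}Gr)Z$, so \eqref{mor} with $F=Z\Phi$ gives \eqref{super}.
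\end{proof}

\begin{lemma}\label{lem:G}
Let $A$ and $p$ be as in Lemma \ref{lem:BIP}, and $0\leq\gamma\leq1$. Then $\mathsf g_\gamma(D_\sigma,A)$ is bounded on $L^p(\R_\sigma\times Y)$ and on $L^p(Y;L^2(\R^2_{t,\sigma}))$. In particular, $G$ is bounded on $S$ for every model operator.
\end{lemma}

\begin{proof}
Let $\BB$ be either space. The last term of \eqref{g} is bounded on $\BB$ by the decay of $e^{-\tau A}$. For the main term we argue as Dore and Venni do in \cite{DV}. The Fourier transform of $1/\cosh$ gives
\[
\arctan\frac\xi\nu=\operatorname{sgn}\xi\,\Big(\frac\pi4+\frac1{4i}\,\pv\!\int\frac{(|\xi|/\nu)^{i\eta}}{\eta\cosh(\pi\eta/2)}\,d\eta\Big).
\]
The operator $\operatorname{sgn}D_\sigma$ is bounded on $\BB$, and the group $U(\eta)=|D_\sigma|^{i\eta}A^{-i\eta}$ grows polynomially on $\BB$. So it suffices to bound $I=\pv\int_{-1}^1U(\eta)\,d\eta/\eta$. The truncated Hilbert transforms are uniformly bounded on $L^p(\R;\BB)$. Hence, as in \cite{CW},
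\[
\|If\|_\BB^p\lesssim\int_{-1}^1\Big\|\pv\!\int_{-1}^1U(\eta+\eta')f\,\frac{d\eta}\eta\Big\|_\BB^pd\eta'\lesssim\int_{-2}^2\|U(\eta)f\|_\BB^p\,d\eta\lesssim\|f\|_\BB^p .
\]
For the last assertion take $p=p_*$ and $\gamma=n/N$, and note that $d(\frac12-\frac1{p_*})=d/N<1$.
\end{proof}

\subsection{Transference}
Let $\HH=L^2(Y)$, and let $\tilde A\geq c>0$ be a second operator with an orthonormal eigenbasis, on a Hilbert space $\tilde\HH$. The objects attached to it carry a tilde. Below, $\Sp$ is the space $S$, or the space $S\cap T$ of Section 6, and $\Sp^*$ is its dual.

\begin{proposition}\label{prop:tr}
Let $Q:\tilde\HH\to\HH$ satisfy $QQ^*=1$, and suppose that
\begin{equation}\label{Q}
A^{1/2}Q\tilde A^{-1/2}\quad\text{and}\quad E=A^{-1/2}(A^2Q-Q\tilde A^2)\tilde A^{-1/2}\quad\text{are bounded}.
\end{equation}
If
\begin{equation}\label{tr1}
\|Q\tilde\NN Q^*F\|_\Sp+\|\tilde Z\tilde\NN Q^*F\|+\|\tilde Z\tilde\NN^*Q^*F\|\lesssim\|F\|_{\Sp^*},
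\end{equation}
then
\begin{equation}\label{tr2}
\|\NN F\|_\Sp+\|Z\NN F\|+\|Z\NN^*F\|\lesssim\|F\|_{\Sp^*}.
\end{equation}
\end{proposition}

\begin{proof}
We have
\[
\langle(e^{it\LL}Q-Qe^{it\tilde\LL})f,g\rangle=i\int_0^t\langle E\tilde Ze^{it'\tilde\LL}f,Ze^{i(t'-t)\LL}g\rangle\,dt'.
\]
If $\tilde Af=\mu f$ and $Ag=\nu g$, this is Duhamel's formula for $L_\nu=L_\mu+(\nu^2-\mu^2)r^{-2}$. The general case follows because both sides are continuous in $f$ and $g$, by Proposition \ref{prop:smooth}. Since $F=QQ^*F$, integration in time gives
\begin{equation}\label{duh}
\langle\NN F,F'\rangle=\langle Q\tilde\NN Q^*F,F'\rangle+i\langle E\tilde Z\tilde\NN Q^*F,Z\NN^*F'\rangle .
\end{equation}
Take $F'=Z\Phi$ and use \eqref{Q} and \eqref{super}. This shows $\|Z\NN F\|\lesssim\|\tilde Z\tilde\NN Q^*F\|\lesssim\|F\|_{\Sp^*}$. Reversing time gives the same bound for $Z\NN^*$. Inserting that bound in \eqref{duh} for general $F'$ proves \eqref{tr2}.
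\end{proof}

\section{Strichartz estimates for smooth cross sections}

In this section $Y$ is smooth and closed, $d\geq1$, and $A=(\Delta_h+n^2)^{1/2}\geq n$. We write $\theta=\mathrm{dist}(y,y')$ and fix $s_0\in(0,1)$ smaller than the injectivity radius.

\subsection{A short-time wave integral}
For $\chi\in C_c^\infty(-s_0,s_0)$ put
\[
M_\chi(z)=\int e^{iz\cos s}\chi(s)e^{isA}\,ds .
\]

\begin{lemma}\label{lem:had}
For $z\geq1$ the kernel of $M_\chi(z)$ is $O(z^{(d-1)/2})$. If $\chi$ is even, the kernel equals
\[
z^{\frac{d-1}2}a(y,y')\chi(\theta)e^{iz\cos\theta}+O\big(z^{\frac{d-3}2}+z^{-\frac12}\big),
\]
where $a$ is bounded and independent of $\chi$.
\end{lemma}

\begin{proof}
Let $e_\beta(\omega)=\omega_+^\beta/\beta!$, continued analytically in $\beta$. For $|s|<s_0$ the Hadamard parametrix \cite[\S17.4]{Ho} reads
\[
\frac{\sin sA}A(y,y')=\operatorname{sgn}s\sum_{j=0}^{j_0}a_j(y,y')\,e_{j-\frac{d-1}2}(s^2-\theta^2)+R(s,y,y'),
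\]
with $a_j$ smooth and $R$ bounded in $C^2$. For even $\chi$ put
\[
W_\chi=\int e^{iz\cos s}\chi(s)\sin s\,\frac{\sin sA}A\,ds .
\]
Its kernel is smooth, so we may assume $\theta>0$. Substitute $\omega=\cos\theta-\cos s$. Then $d\omega=\sin s\,ds$, the function $\chi(s)$ is smooth in $\omega$, and $s^2-\theta^2$ is $\omega$ times a smooth positive function, uniformly in $\theta$. For $b\in C_c^\infty$ we have
\[
\int e_\beta(\omega)b(\omega)e^{-iz\omega}d\omega=(iz)^{-\beta-1}b(0)+O(z^{-\beta-2}).
\]
The contribution of $R$ is $O(z^{-3/2})$, by one integration by parts and van der Corput's lemma. Thus, for a bounded function $a$,
\[
W_\chi(y,y')=-iz^{\frac{d-3}2}a(y,y')\chi(\theta)e^{iz\cos\theta}+O\big(z^{\frac{d-5}2}+z^{-\frac32}\big).
\]
Integration by parts gives $M_\chi=izW_\chi-W_{\chi'/\sin}$, which proves the even case.

An odd cutoff has the form $\chi\sin$ with $\chi$ even, and $M_{\chi\sin}=iAW_\chi$. The kernel of $W_\chi$ is $O(z^{(d-3)/2})$, and that of $A^2W_\chi=-izM_{\chi\sin^2}+M_{(\chi\sin)'}$ is $O(z^{(d+1)/2})$. We conclude by the inequality $\|Af\|_\infty^2\lesssim\|f\|_\infty\|A^2f\|_\infty$. This follows from $A=\frac2\pi\int_0^\infty A^2(A^2+\lambda^2)^{-1}d\lambda$ and $\|(A^2+\lambda^2)^{-1}\|_{\infty\to\infty}\leq\lambda^{-2}$.
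\end{proof}

\subsection{Comparison with integer orders}
Fix a real even Schwartz function $\psi$ with $\int\psi^2=1$ and $\operatorname{supp}\hat\psi\subset(-s_0/2,s_0/2)$. For $m\in\Z$ put $\bar m=\max(m,n)$. For a function $b(m,\nu)$ on $\Z\times[n,\infty)$ put
\[
\NN[b]=\sum_{m\in\Z}b(m,A)\,\NN_{\bar m},
\]
where $\NN_{\bar m}$ is the retarded operator of $-\Delta_x+L_{\bar m}$.

\begin{lemma}\label{lem:Nb}
The operator $\NN[b]$ maps $S^*$ to $S$ in each of the following cases:
\begin{enumerate}
\item[(a)] $b$ is real and $|b|\leq\nu^{-d-1}\langle m-\nu\rangle^{-2}$, with a bound independent of $b$;
\item[(b)] $b=(m-\nu)^j\psi^2(m-\nu)$ for an integer $j\geq0$.
\end{enumerate}
\end{lemma}

\begin{proof}
In case (a) we split $b$ into its positive and negative parts. In case (b) we use $4\mu^j=(\mu^j+1)^2-(\mu^j-1)^2$ to reduce to $b=w(m-\nu)$, where $w\geq0$ is a Schwartz function and $\chi(s)=\int w(\mu)e^{i\mu s}d\mu$ is supported in $(-s_0,s_0)$.

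So we may assume $b\geq0$. The operators $U(t)v=\sum_mb(m,A)^{1/2}e^{it(-\Delta_x+L_{\bar m})}v_m$ are uniformly bounded from $\ell^2L^2$ to $L^2$. By the Keel--Tao theorem it suffices to show $\|U(t)U(0)^*\|_{1\to\infty}\lesssim|t|^{-N/2}$. By \eqref{weber}, this follows if
\[
I(z)=\sum_mb(m,A)\,i^{\bar m}J_{\bar m}(z)
\]
has kernel $O(z^{(d-1)/2})$ for $z>0$.

By Sobolev embedding, $f(A)$ has a bounded kernel if $|f(\nu)|\lesssim\nu^{-d-1}$. Also $|J_{\bar m}(z)|\leq\min(1,z^{\bar m}/\bar m!)$. This settles case (a), and case (b) for $z\leq1$. For $z\geq1$ in case (b), we use
\[
i^mJ_m(z)=\frac1{2\pi}\int_{-\pi}^\pi e^{iz\cos s+ims}ds,\qquad\sum_mw(m-\nu)e^{ims}=\chi(s)e^{i\nu s}\quad(|s|\leq\pi).
\]
The second identity is Poisson summation. The first and van der Corput's lemma give $\sup_m|J_m(z)|\lesssim z^{-1/3}$. Therefore
\begin{equation}\label{I}
I(z)=\frac1{2\pi}M_\chi(z)+\sum_{m<n}w(m-A)\big(i^nJ_n(z)-i^mJ_m(z)\big).
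\end{equation}
Since $\sum_{m<n}w(m-\nu)$ decays rapidly in $\nu$, the last sum has kernel $O(z^{-1/3})$. Lemma \ref{lem:had} completes the proof.
\end{proof}

\begin{proposition}\label{prop:sm}
The operator $A$ has property $(E_k)$ for every $k$ with $N\geq3$.
\end{proposition}

\begin{proof}
We apply Proposition \ref{prop:tr} with
\begin{equation}\label{lift}
\tilde\HH=\ell^2(\Z;L^2(Y)),\qquad(\tilde Av)_m=\bar m\,v_m,\qquad Qv=\sum_m\psi(m-A)v_m .
\end{equation}
Poisson summation gives $QQ^*=1$. For $\nu\geq n$ we have $|\bar m-\nu|\leq|m-\nu|$ and $\bar m/\nu+\nu/\bar m\lesssim\langle m-\nu\rangle$. Hence
\[
\sum_m\Big(\frac\nu{\bar m}+\frac{(\nu^2-\bar m^2)^2}{\nu\bar m}\Big)\psi^2(m-\nu)\lesssim1,
\]
which is \eqref{Q}. The operator $\KK=Q\tilde\NN Q^*=\NN[\psi^2(m-\nu)]$ maps $S^*$ to $S$ by Lemma \ref{lem:Nb}.

By \eqref{mor}, $\|\tilde Z\tilde\NN Q^*F\|^2=2\Re\langle Q\tilde G\tilde\NN Q^*F,F\rangle$. By \eqref{G},
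\begin{gather*}
Q\tilde G\tilde\NN Q^*=G\KK-\frac i4\int\delta_\tau\,\NN[b_{|\tau|}]\frac{d\tau}{\sinh\tau},\\
b_\tau=(e^{-\tau\bar m}-e^{-\tau\nu})\psi^2(m-\nu).
\end{gather*}
The term $G\KK$ maps $S^*$ to $S$ by Lemma \ref{lem:G}. For $\tau>0$ we have
\[
b_\tau=e^{-\tau\nu}\sum_{j=1}^{d+1}\frac{(-\tau)^j}{j!}(m-\nu)^j\psi^2(m-\nu)+O\big(\tau e^{-\tau}\nu^{-d-1}\langle m-\nu\rangle^{-2}\big).
\]
Indeed, for $m\geq n$ the Taylor remainder is at most $(\tau|m-\nu|)^{d+2}e^{-\tau\min(m,\nu)}\psi^2(m-\nu)$, and $\min(m,\nu)\gtrsim\nu/\langle m-\nu\rangle$. For $m<n$ we have $\langle m-\nu\rangle\gtrsim\nu$, so $b_\tau$ and each term of the sum obey the error bound.

By Lemmas \ref{lem:BIP} and \ref{lem:Nb}, $\|\NN[b_\tau]\|_{S^*\to S}\lesssim\tau e^{-c\tau}$. Since $\|\delta_\tau\|_{S\to S}\leq e^{|\tau|}$, the integral converges absolutely. The same argument applies to $\tilde\NN^*$. This proves \eqref{tr1}.
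\end{proof}

\section{The proof of Theorem \ref{thm1} and its corollaries}

\subsection{Induction on the dimension}
Let $Y$ be a section and $P=P_0+B\geq0$. The form of $B$ is infinitesimally bounded with respect to $P_0$. So $P$ has form domain $H^1(Y)$ and compact resolvent. Let $\Pi$ be the projection onto $\ker P$, and put $A=(P+\Pi)^{1/2}\geq c>0$. By interpolation, $A^{1/2}$ has domain $H^{1/2}(Y)$.

\begin{proposition}\label{prop:main}
Let $d,k\geq0$ and $N=d+1+k\geq3$. Then $A$ has property $(E_k)$. If $k\geq1$, so does $\sqrt P$.
\end{proposition}

\begin{proof}
We use induction on $d$, for all $k$ at once. For $d=0$ we have $k\geq2$, and Lemma \ref{lem:mode} applies to all of $L^2(Y)$.

Let $d\geq1$ and take $(Y_j,A_j,\chi_j)$ from Lemma \ref{lem:cut}. Each $A_j$ has property $(E_k)$. For a smooth model this is Proposition \ref{prop:sm}. For $Y_j=\Sigma Y'$ it is, by \eqref{prod}, property $(E_{k+1})$ of $\sqrt{P'}$, which holds by induction. By \eqref{mor} and Lemma \ref{lem:G}, each $A_j$ then satisfies \eqref{tr2} with $\Sp=S$.

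Put $\tilde\HH=\bigoplus L^2(Y_j)$, $\tilde A=\bigoplus A_j$ and $Qv=\sum\chi_jv_j$. Then $QQ^*=1$ and \eqref{tr1} holds. Condition \eqref{Q} follows from Lemma \ref{lem:cut}, because $A^2-P_0=B+\Pi$ maps $H^{1/2}$ to $H^{-1/2}$. By Proposition \ref{prop:tr}, $A$ has property $(E_k)$.

Finally,
\begin{equation}\label{split}
e^{it\LL_{\sqrt P}}=e^{it\LL_A}(1-\Pi)+e^{it\LL_{\sqrt P}}\Pi .
\end{equation}
By Lemma \ref{lem:GN}, $\Pi$ is bounded on $L^p(Y)$ for $p_*'\leq p\leq p_*$ and satisfies the hypothesis of Lemma \ref{lem:mode}. Hence $\sqrt P$ has property $(E_k)$ for $k\geq1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1}]
Take $k=0$. Part (b) follows from property $(E_0)$ of $A$. Part (a) follows from it together with \eqref{split} and Lemma \ref{lem:mode}.

For (c), let $0\neq\varphi\in\ker P$. The operator $L_0$ is conjugate to the radial Laplacian of $\R^2$. So
\[
u=r^{-\frac{n-2}2}\varphi(y)\,\big(e^{-it\Delta_{\R^2}}e^{-|\cdot|^2}\big)(r)
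\]
is an $L^2$ solution, and $u(t)\notin L^{2n/(n-2)}(X)$ for every $t$. The function $F=1_{[0,1]}(t)u$ lies in every $L^{\tilde q'}L^{\tilde p'}$, and its Duhamel integral equals $u$ for $t\geq1$. Thus \eqref{hom} and \eqref{inhom} fail for $q=2$. The case $\tilde q=2$ follows by duality and time reversal.
\end{proof}

\subsection{The corollaries}
\begin{proof}[Proof of Corollary \ref{cor1}]
Let $\Omega$ be a polyhedral cone. Let $Y$ be the completion of $\Omega\cap\mathbb S^{n-1}$ in its path metric, truncated at $\pi$. Take $V_0=0$, and let $\Gamma$ be the boundary or the empty set. Near a boundary ray, $\Omega$ coincides with $\R\times\Omega'$ for a polyhedral cone $\Omega'\subset\R^{n-1}$. The points of $Y$ over this ray correspond to the components of $\Omega'$. Near each of them $Y$ is the suspension of the cross section of that component. By induction, $Y$ is a section.

Since the vertex and edges have zero capacity, $\LL$ is the Dirichlet or Neumann Laplacian. As $P\geq(n-2)^2/4>0$, Theorem \ref{thm1}(b) applies.

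For a bounded polyhedron we argue as in \cite{BGT,BFHM}. Let $u$ be a solution spectrally localized to $(1-\Delta)^{1/2}\sim\lambda$. Let $\chi$ be a radial cutoff equal to one near a point of $\overline\Omega$, with support so small that $\Omega$ coincides there with its tangent cone. Then $\chi u$ satisfies the boundary condition and solves the equation on that cone with a forcing term of $L^2$ norm $O(\lambda\|u_0\|)$. So $\|\chi u\|_{L^q(I;L^p)}\lesssim\|u_0\|$ when $|I|\leq1/\lambda$.

Summing over finitely many cutoffs and $O(\lambda)$ intervals gives the bound $\lambda^{1/q}\|u_0\|$. The dyadic pieces are summed by the Littlewood--Paley inequality, which follows from the Gaussian heat kernel bounds on a Lipschitz domain and \cite{Bl}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor2}]
Take $Y=\mathbb S^{n-1}$ and $\Gamma=Y\cap\bigcup E_j$. At $y_0\in\Gamma$, write $Y=\Sigma Y'$, where $Y'$ is the unit sphere of $y_0^\perp$. The terms with $y_0\notin E_j$ are bounded near $y_0$. The others add up to $V'/\sin^2\rho$, where $V'$ comes from the subspaces $E_j\cap y_0^\perp$. By induction, $Y$ is a section. By the sharp Hardy inequality, $H\geq c|x|^{-2}$ if and only if $\pp_0\geq c$. Now apply Theorem \ref{thm1}.
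\end{proof}

\section{The proof of Theorem \ref{thm2}}

Let $k=0$ and $d\geq2$, and keep the notation of Section 4, in particular \eqref{lift}. Lowering $\alpha$ if necessary, we may assume $d/2\leq\alpha<n/2$ and $\alpha>1$. Define $\ell<\infty$ by $\frac12-\frac1\ell=\frac1{2\alpha}$, so that $H^1(Y)\subset L^\ell(Y)$. Put
\[
\|u\|_T=\|r^{-1}u\|_{L^\ell(Y;L^2(dt\,r^{n-1}dr))},\qquad\Sp=S\cap T .
\]
We use weights $\omega=w(y)r^{-\alpha}$ with $w>0$ and $\|w\|_{L^2(Y)}\leq1$; all constants are independent of $w$. By H\"older's inequality and its converse, $\|u\|_T=\sup_\omega\|\omega^{1/\alpha}u\|$, and every $F\in T^*$ can be written as $\omega^{1/\alpha}\Phi$ with $\|\Phi\|\leq2\|F\|_{T^*}$.

\subsection{An anisotropic endpoint estimate}

\begin{lemma}\label{lem:K}
The operators $K(t)=Qe^{it\tilde\LL}Q^*$ satisfy
\[
\|\omega K(t)\omega f\|\lesssim|t|^{-\alpha}\|f\|,\qquad\|K(t)\omega f\|_{L^2(1\leq|t|\leq2;\,L^\infty(X))}\lesssim\|f\|.
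\]
\end{lemma}

\begin{proof}
By \eqref{weber}, $K(t)$ has kernel $i(2t)^{-n/2}e^{-i(r^2+r'^2)/4t}\kappa(z,y,y')$. Here $\kappa$ is the kernel of $z^{-(d-1)/2}I(z)$ for $b=\psi^2(m-\nu)$. We claim that
\begin{equation}\label{kappa}
\kappa=a_*(y,y')e^{iz\cos\theta}+\kappa_1,\qquad|\kappa_1|+|\partial_z\kappa_1|\lesssim\langle z\rangle^{-5/6},
\end{equation}
with $a_*$ bounded and supported in $\theta<1$. For $z\geq1$ this follows from \eqref{I} and the even case of Lemma \ref{lem:had}, since $\partial_zM_\chi=iM_{\chi\cos}$ and $2J_m'=J_{m-1}-J_{m+1}$. For $z\leq1$ it follows from $|J_m(z)|\leq z^m/m!$ for $m\geq0$, and $\bar m\geq n$.

Put $\epsilon=\alpha-d/2\in[0,\frac12)$ and $g=r^{d/2}f\in L^2(dr\,dy)$. For the first estimate we may take $t=\frac12$, by scaling. By Cauchy--Schwarz in $y$ and $y'$, it suffices that the kernel $(rr')^{-\epsilon}\kappa(rr',y,y')$ be bounded on $L^2(dr)$ uniformly in $y,y'$. For the main term this is Pitt's inequality $\||\xi|^{-\epsilon}\hat g\|\lesssim\||r|^\epsilon g\|$, since $\cos\theta\geq\frac12$. For $\kappa_1$ it is Schur's test, since $\int_0^\infty z^{-\epsilon-1/2}|\kappa_1|\,dz\lesssim1$.

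For the second estimate, note that $\kappa_1$ is bounded in $H^1(0,\infty)$. So $\kappa(\cdot,y,y')$ is the restriction of the Fourier transform of a measure of total variation $O(1)$. Hence, for $1\leq t\leq2$,
\begin{align*}
\|K(t)\omega f\|_\infty&\lesssim\int_Yw(y')\sup_{\xi}\Big|\int_0^\infty e^{i\xi r-ir^2/4t}\,r^{-\epsilon}g(r,y')\,dr\Big|\,dy'\\
&\lesssim\int_Yw(y')\big\|e^{-it\partial_r^2}\big(r_+^{-\epsilon}g(\cdot,y')\big)\big\|_{L^\infty(\R)}\,dy'.
\end{align*}
Now $r_+^{-\epsilon}L^2\subset L^1+L^2$. We apply the one-dimensional dispersive and $L^4_tL^\infty$ Strichartz estimates, and then Cauchy--Schwarz in $y'$.
\end{proof}

\begin{proposition}\label{prop:T}
The operator $A=(\Delta_h+n^2)^{1/2}$ satisfies \eqref{tr2} with $\Sp=S\cap T$.
\end{proposition}

\begin{proof}
We verify \eqref{tr1} for \eqref{lift}.

{\bf Step 1: $\KK$ maps $\Sp^*$ to $\Sp$.} We know that $\KK:S^*\to S$. By Lemma \ref{lem:K}, the Keel--Tao theorem applies to $Qe^{it\tilde\LL}$ with $\BB=\omega L^2$, $\BB_\vartheta=\omega^\vartheta L^2$ and $\varsigma=\alpha>1$. So $\omega^{1/\alpha}\KK\omega^{1/\alpha}$ is bounded on $L^2$. Applying this to the average of two weights gives $\KK:T^*\to T$.

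It remains to prove $\KK:T^*\to S$. The same proof applies to $\KK^*$, which gives $\KK:S^*\to T$ by duality. Let $\KK_j$ be the part of $\KK$ with $2^j\leq t-t'<2^{j+1}$. With $\beta=\frac12-\frac1p$, consider the estimate
\begin{equation}\label{Kj}
\|\KK_j\omega^\vartheta\Phi\|_{L^2_tL^p}\lesssim2^{j(1-\alpha\vartheta)/2}\,2^{j(1-n\beta)/2}\|\Phi\| .
\end{equation}
By scaling it reduces to $j=0$, and then to $\Phi$ supported in a unit time interval. It holds for $(\vartheta,\beta)=(0,0)$, $(\frac1\alpha,0)$ and $(0,\frac1n)$, by the homogeneous estimates for $Qe^{it\tilde\LL}$. It holds for $(1,\frac12)$ by Lemma \ref{lem:K} and Minkowski's inequality. The point $(\frac1\alpha,\frac1n)$ is interior to the convex hull of these four points, because $\alpha>1$ and $n>2$. By complex interpolation, \eqref{Kj} holds near that point.

Write $\Phi=\sum_l\Phi_l$ with disjoint supports on which $\omega^{1/\alpha}\sim2^{-l/2}$, and put $u_j=\KK_j\omega^{1/\alpha}\Phi$. Let $p_\pm$ correspond to $\beta=(1\pm2\eta)/n$ with $\eta>0$ small. Apply \eqref{Kj} to each $\Phi_l$, with $\vartheta$ slightly above or below $1/\alpha$ according to the sign of $j-l$. This gives
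\[
2^{\pm\eta j}\|u_j\|_{L^2_tL^{p_\pm}}\lesssim\sum_l2^{-c|j-l|}\|\Phi_l\| .
\]
Since $(L^{p_-},L^{p_+})_{1/2,2}=L^{p_*,2}\subset L^{p_*}$, the $J$-method of real interpolation at each fixed time yields
\[
\Big\|\sum_ju_j\Big\|_S^2\lesssim\sum_{j,\pm}2^{\pm2\eta j}\|u_j\|_{L^2_tL^{p_\pm}}^2\lesssim\|\Phi\|^2 .
\]

{\bf Step 2: the smoothing terms.} For $\nu\geq n$, the function $|\tau|e^{\tau-\nu|\tau|}/\sinh\tau$ has $L^1$ norm $O(1/\nu)$ and total variation $O(1)$. By \eqref{g}, $|\partial_\nu\mathsf g_1(\xi,\nu)|\lesssim(\nu+|\xi|)^{-1}$. Therefore
\[
|\mathsf g_1(\xi,\bar m)-\mathsf g_1(\xi,\nu)|\lesssim\langle m-\nu\rangle^2(\nu+|\xi|)^{-1}.
\]
Put $\mathcal R=Q\tilde G-GQ$. By Plancherel's theorem and the Sobolev inequalities on $\R_\sigma\times Y$ and on $Y$,
\[
\|\mathcal Rv\|_\Sp\lesssim\|r^{\frac{n-2}2}\mathcal Rv\|_{L^2_tH^1(\R_\sigma\times Y)}\lesssim\|r^{-1}v\|\leq\|\tilde Zv\| .
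\]
Take $v=\tilde\NN Q^*F$, for which $\|\tilde Zv\|<\infty$. By Lemma \ref{lem:G}, $G$ is bounded on $\Sp$. So \eqref{mor} and Step 1 give
\[
\|\tilde Zv\|^2=2\Re\langle G\KK F+\mathcal Rv,F\rangle\lesssim\big(\|F\|_{\Sp^*}+\|\tilde Zv\|\big)\|F\|_{\Sp^*}.
\]
The same holds for $\tilde\NN^*$, and \eqref{tr1} follows.
\end{proof}

\subsection{Adding the potential}
Write $V_0=V_1+V_2$ with $V_1$ bounded and $\|V_2\|_{L^\alpha}$ small. Then $A_2=(A^2+V_2)^{1/2}\geq1$ has domain $H^1(Y)$. Let $F$ and $F'$ have compact support in $\R\times X$, and take values in the span of finitely many eigenfunctions of $A_2$ and of $A$ respectively. Both classes are dense in $L^1_tL^2\cap\Sp^*$. As in \eqref{duh},
\[
\langle\NN_{A_2}F,F'\rangle=\langle\NN_AF,F'\rangle+i\langle r^{-2}V_2\NN_{A_2}F,\NN_A^*F'\rangle .
\]
The last term is at most $\|V_2\|_{L^\alpha}\|\NN_{A_2}F\|_T\|\NN_A^*F'\|_T$. Here $\|\NN_{A_2}F\|_T$ is finite, by Proposition \ref{prop:smooth} and $H^1(Y)\subset L^\ell(Y)$. Proposition \ref{prop:T} and its dual give
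\[
\|\NN_{A_2}F\|_\Sp+\|r^{-1}A^{1/2}\NN_{A_2}F\|\lesssim\|F\|_{\Sp^*}+\|V_2\|_{L^\alpha}\|\NN_{A_2}F\|_T .
\]
We absorb the last term, and argue in the same way for $\NN_{A_2}^*$. Since $A^{1/2}$ and $A_2^{1/2}$ define equivalent norms, $A_2$ satisfies \eqref{tr2}.

Let $\Pi$ be the projection onto $\ker P\subset H^1(Y)$. The difference $P+\Pi-A_2^2$ is $B$ plus a bounded operator. Proposition \ref{prop:tr} with $Q=1$ and $\tilde A=A_2$ shows that $(P+\Pi)^{1/2}$ has property $(E_0)$. Statements (a), (b) and (c) now follow exactly as in the proof of Theorem \ref{thm1}.

\subsection{Optimality of the exponent}
The example uses a sequence of shrinking wells, in the spirit of Duyckaerts \cite{Du}. For large $j$ choose disjoint balls of radius $j2^{-j}$ in $Y$, whose centres $y_j$ converge. Put $V_0=2^{4j}\,\mathrm{dist}(y,y_j)^2$ on the $j$-th ball and $V_0=0$ elsewhere. Then
\[
\int_YV_0^\alpha\lesssim\sum_jj^{d+2\alpha}2^{-j(d-2\alpha)}<\infty\qquad\text{for }\alpha<d/2 .
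\]
Define $P$ by its form on $H^1(Y)\cap L^2(V_0\,dy)$. In the coordinates $r=1+2^{-j}x$, $y=\exp_{y_j}(2^{-j}\eta)$, on the set $|(x,\eta)|<j$, the operator $2^{-2j}\LL$ differs from
\[
H_0=-\partial_x^2-\Delta_\eta+|\eta|^2
\]
by a second-order operator with coefficients $O(j^32^{-j})$.

The function $v=e^{itd}e^{-|\eta|^2/2}\,e^{-it\partial_x^2}e^{-x^2}$ solves $i\partial_tv+H_0v=0$. Cut it off smoothly to $|(x,\eta)|<j$. For fixed $t_0$, the result solves the rescaled equation on the cone with an error that tends to zero in $L^1([0,t_0];L^2)$ as $j\to\infty$. The estimate \eqref{hom} is invariant under this rescaling. If it held, Duhamel's formula would therefore give $\|v\|_{L^q([0,t_0];L^p)}\leq C$ with $C$ independent of $t_0$.

But $\|v(t)\|_{L^p}\sim\langle t\rangle^{-(1/2-1/p)}$, and $q(\frac12-\frac1p)=\frac2n<1$ when $q<\infty$. So $v\notin L^q((0,\infty);L^p)$. This contradiction completes the proof of Theorem \ref{thm2}. \qed

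\end{document}
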